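\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rel}{Rel}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\dten}{\otimes^{\mathbb L}}

\begin{document}
\title{Higher-Order Stability in All Degrees for Unordered Configuration Spaces}
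\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Himes proved secondary and higher-order homological stability for unordered configuration spaces in ranges of slope less than one. We remove the restriction on the range. For every prime $p$ and every connected manifold of finite type, open or closed, the mod $p$ homology of the configuration spaces is finitely presented over a free graded-commutative algebra of stabilization operators. The hard case is even dimension and odd $p$, where we calculate the homology from the cup product of the manifold. We deduce sharp secondary stability at odd primes in dimensions greater than two. We also prove Himes's conjecture on integral secondary stability for closed manifolds of even dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Conf_k(M)$ be the space of $k$-element subsets of $M$. Throughout, $M$ is a connected topological manifold of dimension $n\geq2$ and of finite type: it is the interior of a compact manifold with possibly empty boundary. It need not be orientable. For a prime $p$, we write $\F=\F_p$ and study
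\[
\cH(M)=\bigoplus_{k,i}H_i(\Conf_k(M);\F).
\]
A class of bidegree $(k,i)$ has \emph{weight} $k$ and \emph{slope} $i/k$. We show that stability accounts for all of $\cH(M)$, up to a finite amount of data.

\subsection{Homological Stability and Secondary Homological Stability}
If $M$ is open, an embedding $M\sqcup\R^n\to M$ whose restriction to $M$ is isotopic to the identity makes each $z\in\cH(\R^n)$ act on $\cH(M)$ by a stabilization map $t_z$. McDuff \cite{McD} and Segal \cite{Seg} proved stability for the class $e$ of a point, in a range of slope $1/2$. Kupers--Miller \cite{KM15} raised the slope to $1$ for $p$ odd and $n\geq3$. For closed manifolds, the homology is eventually periodic \cite{Nag,CP,KM16}.

Himes \cite[Theorems 1.1 and 1.2]{Him} showed that the cone of $t_e$ is itself stable under a second map, and he constructed the maps needed to say the same for closed manifolds. When $p=2$ or $n=2$, he obtained a sequence of such theorems with slopes tending to $1$. Randal-Williams \cite[Theorem A]{RW25} has since produced such sequences for a large class of $E_2$-algebras, again in slopes below $1$. Above that line, there is the rational extremal stability of Knudsen--Miller--Tosteson \cite{KMT}, and there are the calculations recalled below.

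Himes's theorems leave three cases open: slopes at least $1$, odd primes when $n\geq3$, and integral coefficients when $M$ is closed and $n$ is even. We treat them in this order.

\subsection{Stability in All Degrees}

\begin{theorem}\label{thm:all}
For every $M$ and every prime $p$, there are a free graded-commutative bigraded $\F$-algebra $\cP$ and a differential graded $\cP$-module $\cK$, free of finite rank as a bigraded module, with $H(\cK)\cong\cH(M)$. The bidegrees of the generators of $\cP$ and of $\cK$ depend only on $n$, $p$, and the mod $p$ Betti numbers of $M$ with trivial and with orientation coefficients. Moreover:
\begin{enumerate}
\item There is an integer $k_0$ such that, for every $\lambda>0$, the quotient of $\cK$ by the generators of $\cP$ of slope less than $\lambda$ has no homology for $i<\lambda(k-k_0)$. The quotient by all the generators has no homology in any degree for $k>k_0$.
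\item The $\cP$-module $\cH(M)$ is finitely presented. It is free over the subalgebra on all but finitely many of the generators. Its two-variable Poincar\'e series is that of $\cP$ times a rational function.
\item If $M$ is open, the generators attached to a point of $M$ act as maps $t_z$, up to sign and terms of higher filtration (see Proposition \ref{prop:geometric}).
\end{enumerate}
\end{theorem}

Since $\cK$ is free, dividing by polynomial generators is the same as taking an iterated mapping cone. So Part (1) is higher-order stability with no bound on the slope. In high slopes one must also stabilize by classes attached to the positive-degree homology of $M$, which is why $\cP$ depends on the Betti numbers.

If $n$ is odd or $p=2$, the differential of $\cK$ is zero and the theorem is essentially the calculation of B\"odigheimer--Cohen--Taylor \cite{BCT}. In the remaining case, we first have to calculate $\cH(M)$.

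For a graded vector space $V$, let $\Gamma(V)$ be the tensor product of the polynomial algebra on $V_0$, the exterior algebra on the odd part, and the divided power algebra on the positive even part. Consider the Borel--Moore homology groups
\[
H=H^{BM}_*(M;\F^{\mathrm{or}}),\qquad H'=H^{BM}_*(M;\F),
\]
placed in weights $1$ and $2$. If the diagonal sends $y\in H'$ to $\sum x'\otimes x''\in H\otimes H$, put $q(y)=\sum x'x''$. Thus $q$ is dual to the cup product. The group $H_0$ is nonzero exactly when $M$ is closed and orientable. In that case, let $x_0$ be the class of a point and put
\[
\bar\Gamma=\Gamma(H)/(x_0^2),\qquad H''=H'_{>0}.
\]
Otherwise, put $\bar\Gamma=\Gamma(H)$ and $H''=H'$. Let $A=\Gamma(H'')$, and let $T\subset\bar\Gamma$ be the subalgebra generated by $H$. Then $T$ is finite-dimensional and $q$ makes it an $A$-module (Lemma \ref{lem:T}).

\begin{theorem}\label{thm:formula}
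If $n$ is even and $p$ is odd, there is an isomorphism of bigraded vector spaces
\[
\cH(M)\cong\Ext_A(T,\F)\otimes\mathcal Q.
\]
Here a class dual to an element of $\Tor^A_s(T,\F)$ of weight $k$ and internal degree $d$ has bidegree $(k,nk-d-s)$, and $\mathcal Q$ is the free graded-commutative algebra on the generators listed at the end of Section \ref{sec:even}.
\end{theorem}

In particular, for $M$ closed and orientable, $\cH(M)$ depends only on the ring $H^*(M;\F)$. The closest earlier result is due to Bianchi--Stavrou \cite{BS}. They proved a formula of this kind, together with finite generation and eventual freeness, for orientable surfaces with one boundary component. For the closed torus, Chen--Zhang \cite{CZ} and Idrissi--Roca i Lucio \cite{IR} obtained results for $k\leq2p$. The rational analogue is due to F\'elix--Thomas \cite{FT} and Knudsen \cite{Knu}.

\subsection{Secondary Homological Stability at Odd Primes}
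Let $p$ be odd and $n\geq3$. Put $\epsilon=p$ if $M$ is closed, orientable and of even dimension, and $\epsilon=1$ otherwise. Let $b=\dim H_1(M;\F)$. For $m\geq1$, put
\[
\lambda_m=2-\frac2p-\frac2{p^{m+1}},\qquad
c_m=(\epsilon-1)\lambda_m+b(\lambda_m-1)+\sum_{s=1}^m\Big(1-\frac2{p^s}\Big)+\kappa_m,
\]
where $\kappa_m=\max(0,2\lambda_m-3)$ if $M$ is an orientable $4$-manifold, and $\kappa_m=0$ otherwise.

\begin{theorem}\label{thm:odd}
There is a regular sequence of operators $e^\epsilon,v_1,v_2,\ldots$ on $\cH(M)$, where $e^\epsilon$ has bidegree $(\epsilon,0)$ and $v_m$ has bidegree $(p^{m+1},2p^{m+1}-2p^m-2)$. If $M$ is open, they can be taken to be maps $t_z$. For every $m\geq1$, the quotient
\[
\cH(M)/(e^\epsilon,v_1,\ldots,v_{m-1})
\]
vanishes for $i<\lambda_mk-c_m$. The slope $\lambda_m$ is optimal for every $M$. The constant $c_m$ is optimal whenever $\kappa_m=0$.
\end{theorem}

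The case $m=1$ is ordinary stability or periodicity, with slope $\lambda_1\geq10/9$. Writing the cokernel of $e^\epsilon$ as relative homology, the case $m=2$ says that
\[
v_1\colon H_i(\Conf_k(M),\Conf_{k-\epsilon}(M);\F)\to H_{i+2p^2-2p-2}(\Conf_{k+p^2}(M),\Conf_{k+p^2-\epsilon}(M);\F)
\]
is always injective, and is an isomorphism for $i<\lambda_2k-c_2+2-2/p$. For $M=\R^n$ or $n$ odd, these numbers can also be extracted from \cite{CLM,BCT}.

\subsection{Integral Secondary Homological Stability}
A closed manifold of even dimension has no integral stabilization map in general. As a substitute for relative homology, Himes \cite[Section 6]{Him} proposed the hyper Tor groups
\[
\Tor^D(C^*(\Conf(M);\Z),\Z),
\]
where $D$ is the divided power algebra over $\Z$ on one variable (compare Nagpal--Snowden \cite{NS}). He conjectured that these groups stabilize and asked for a secondary stabilization map between them. We let $D$ act by the transfers; Section \ref{sec:integral} gives the chain-level action. Let $\Rel^i_k(M)$ be the part of hyper Tor of weight $k$ and cohomological degree $i$.

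\begin{theorem}\label{thm:integral}
Let $M$ be closed and of even dimension. Put $\mu=2/3$ if $n=2$ and $\mu=3/4$ if $n\geq4$. There is a chain map inducing maps
\[
\Rel^{i+1}_{k+2}(M)\to\Rel^i_k(M)
\]
that are injective for $i<\mu(k+2)-1$ and bijective for $i<\mu(k+2)-2$.
\end{theorem}

These are the slopes that Himes found for open manifolds.

\subsection{Proof Sketch of the Calculation}
A configuration is a point of a symmetric product with no repeated entry. This describes the Borel--Moore chains on $\Conf(M)$ as a derived tensor product $N\dten_S\F$ of free simplicial commutative algebras. The description goes back to B\"odigheimer--Cohen--Milgram \cite{BCM}; see also Kallel \cite{Kal} and Randal-Williams \cite[Theorem 1.1]{RW23}.

Our main step is to show that, after removing a class of degree zero, the $S$-module $N$ is formal. By Cartan's calculation, $\pi_*S$ is freely generated under divided powers by $H'$ and by additive operations applied to $H'$. These operations vanish on products, so their values die in $N$. The subalgebra that they generate then acts through a contractible simplicial algebra. What is left is the action of $A$, and it factors through the finite-dimensional algebra $T$.

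\subsection{Outline}
Section \ref{sec:operations} is about homotopy operations, and Section \ref{sec:model} sets up the model for configuration spaces. We prove Theorem \ref{thm:formula} in Section \ref{sec:even}, Theorems \ref{thm:all} and \ref{thm:odd} in Section \ref{sec:stab}, and Theorem \ref{thm:integral} in Section \ref{sec:integral}.

\section{Homotopy Operations and Their Slopes}\label{sec:operations}

In this section, $p$ is odd. We recall Cartan's generators, estimate their slopes, and show that they vanish on products.

We identify simplicial modules with chain complexes by the Dold--Kan correspondence. A graded vector space is a complex with zero differential. The levelwise symmetric algebra functor $\Sym=\bigoplus_w\Sym^w$ preserves homotopies, so over a field $\pi_*\Sym(U)$ is a functor of $\pi_*U$.

Let $B$ be a simplicial commutative ring. Its normalized chains $C(B)$ form a strictly graded-commutative differential graded algebra, with natural divided powers on elements of positive even degree \cite{Car,Ric}. Divided powers of cycles are cycles, and they descend to $\pi_*B$. So a choice of cycles indexed by a basis of $V$ gives a map of differential graded algebras $\Gamma(V)\to C(B)$. For $r\geq2$, we have
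\begin{equation}\label{eq:pd}
\gamma_r(a+a')=\sum_s\gamma_s(a)\gamma_{r-s}(a'),\qquad
\gamma_r(aa')=\begin{cases}a^r\gamma_r(a')&|a|,|a'|\text{ even},\ |a'|>0,\\0&|a|,|a'|\text{ odd}.\end{cases}
\end{equation}
A class $\theta\in\pi_d\Sym^w(\Sigma^j\F)$ defines a natural operation $\theta\colon\pi_jB\to\pi_dB$ on simplicial commutative $\F$-algebras. It satisfies $\theta(ra)=r^w\theta(a)$ for $r\in\pi_0B$, and it is additive if $\theta$ is primitive.

\begin{theorem}[Cartan \cite{Car}; see Milgram \cite{Mil} for the weights]\label{thm:cartan}
As a Hopf algebra with divided powers, $\pi_*\Sym(\Sigma^j\F)$ is $\Gamma$ of the span of a set $G_j$ of primitive elements. The sets $G_0$ and $G_1$ contain only the fundamental class. For $j\geq1$, an element of $G_j$ with weight and degree $(w,d)$ contributes the following elements to $G_{j+1}$:
\begin{enumerate}
\item if $d$ is odd, one element with weight and degree $(w,d+1)$;
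\item if $d$ is even, elements with weights and degrees $(p^rw,p^rd+1)$ and $(p^{r+1}w,p^{r+1}d+2)$ for each $r\geq0$.
\end{enumerate}
\end{theorem}

This is the calculation of the iterated bar construction that gives $H_*(K(\Z,j);\F)$. The new generators are suspensions and transpotences. Let $\iota_j\in G_j$ be the fundamental class. All other elements of $G_j$ have weight at least $p$.

\begin{lemma}\label{lem:slopes}
Let $\nu\geq j$ be even. For an element of $G_j\setminus\{\iota_j\}$ of weight $w$ and degree $d$, put $h=\nu w-d$.
\begin{enumerate}
\item We have $h/w\geq\nu-j+1-2/p$. In particular, $d<wj$.
\item If $j=\nu\geq4$, the elements with $h/w<2-2/p$ are $u_m$ and $v_m$ for $m\geq1$, where $(w,h)$ equals
\[
(p^m,\,2p^m-2p^{m-1}-1)\quad\text{and}\quad(p^{m+1},\,2p^{m+1}-2p^m-2),
\]
respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
A step of the recursion sends $(w,h)$ to $(p^rw,p^rh-1)$ or $(p^{r+1}w,p^{r+1}h-2)$. Our element descends in $\ell\geq1$ steps from $\iota_{j-\ell}$, where $j-\ell$ is even and the first step raises the weight. That step lowers $h/w$ by at most $2/p$, and each later step lowers it by at most $1/p$. Hence
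\[
h/w\geq\nu-j+\ell-(\ell+1)/p,
\]
which gives Part (1).

If $j=\nu$, then $\ell$ is even, and $\ell\geq4$ gives $h/w>2$. Let $\ell=2$. The first step gives $(p^r,2p^r-1)$ or $(p^r,2p^r-2)$ with $r\geq1$. The former has odd degree, so it leads only to $(p^r,2p^r-2)$. The latter leads to ratios at least $2-3/p^2\geq2-2/p$ if $r\geq2$. If $r=1$, it leads exactly to the $u_m$ and $v_m$.
\end{proof}

The next lemma is the key input. Its analogue at the prime $2$ is due to Dwyer \cite{Dwy}.

\begin{lemma}\label{lem:products}
Let $B$ be a simplicial commutative $\F$-algebra, and let $a\in\pi_iB$ and $a'\in\pi_jB$ with $i,j\geq1$. Then $\theta(aa')=0$ for every $\theta\in G_{i+j}\setminus\{\iota_{i+j}\}$.
\end{lemma}

\begin{proof}
Let $\theta$ have weight $w$ and degree $d$, so that $d<w(i+j)$. Represent $a$ and $a'$ by maps from $V_1=\tilde\F[(S^1)^{\wedge i}]$ and $V_2=\tilde\F[(S^1)^{\wedge j}]$. It suffices to show that the natural map
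\[
\Sym^w(V_1\otimes V_2)=(V_1^{\otimes w}\otimes V_2^{\otimes w})_{\mathfrak S_w}\longrightarrow\Sym^wV_1\otimes\Sym^wV_2
\]
is zero on $\pi_d$. We show that its component in $\pi_*\Sym^wV_1\otimes\pi_m\Sym^wV_2$ vanishes for $m<wj$. Together with the symmetric statement, this covers every component of degree $d$.

Put $Y=(S^1)^{\wedge(i-1)}$, and let $\Delta\subset Y^{\wedge w}$ be the locus where two coordinates agree. Then $V_1^{\otimes w}$ has the quotient
\[
F=\tilde\F[Y^{\wedge w}/\Delta]\otimes\tilde\F[S^1]^{\otimes w},
\]
which is levelwise free over $\F[\mathfrak S_w]$. We claim that $\Sym^wV_1\to F_{\mathfrak S_w}$ is a weak equivalence. It is the diagonal of a bisimplicial map. In a fixed simplicial degree of $Y$, this map is the projection of
\[
\bigoplus_{\sum w_\sigma=w}\ \bigotimes_\sigma\Sym^{w_\sigma}(\Sigma\F)
\]
onto the summands with all $w_\sigma\leq1$, where $\sigma$ runs over the simplices of $Y$ other than the basepoint. The other summands are acyclic because $\pi_*\Sym(\Sigma\F)$ is exterior on one class. This proves the claim.

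A linear functional on $\pi_m\Sym^wV_2$ is induced by an invariant map $f\colon V_2^{\otimes w}\to\Sigma^m\F$. The homotopy of the source lies in degree $wj>m$, so $f$ is zero in the derived category of $\F[\mathfrak S_w]$. Hence so is $F\otimes f$. As $F\otimes V_2^{\otimes w}$ is levelwise free, $F\otimes f$ is equivariantly nullhomotopic. Therefore the composite
\[
\Sym^w(V_1\otimes V_2)\to\Sym^wV_1\otimes\Sigma^m\F\xrightarrow{\ \simeq\ }F_{\mathfrak S_w}\otimes\Sigma^m\F,
\]
which factors through $(F\otimes f)_{\mathfrak S_w}$, is zero on homotopy groups.
\end{proof}

\section{A Model for the Configuration Spaces of a Manifold}\label{sec:model}

In this section, we give the simplicial form of the presentation in \cite{BCM,RW23}, with orientation coefficients. Then we treat the cases where $n$ is odd or $p=2$.

\begin{definition}
Let $R$ be $\Z$ or $\F$. Let $\tilde M^+$ be the one-point compactification of the orientation double cover of $M$. Let $\tilde X$ be its singular simplicial set, with the involution $\tau$. Put
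\[
U=\tilde R[\tilde X]/(\tau+1),\qquad U'=\tilde R[\tilde X]/(\tau-1).
\]
These have bases $x_\sigma$ (defined up to sign) and $y_\sigma$, indexed by the simplices of $\tilde X/\tau$ other than the basepoint. Give $U$ weight $1$ and $U'$ weight $2$. Put $\cL=\Sym(U)/(x_\sigma^2)$ if $n$ is even, and $\cL=\Lambda(U)$ if $n$ is odd.
\end{definition}

For $R=\F$, we have $\pi_*U=H$ and $\pi_*U'=H'$.

\begin{proposition}\label{prop:model}
There are isomorphisms $H^i(\Conf_k(M);R)\cong\pi_{nk-i}\cL_k$, compatible with open embeddings and disjoint unions.
\end{proposition}

\begin{proof}
For a pointed space $Z$ with an involution, let $Y_k(Z)$ be the quotient of $Z^{\wedge k}$ by the tuples having two entries in the same orbit. This functor preserves equivariant homotopies and commutes with geometric realization. A compact manifold and its boundary have the homotopy type of a CW pair, so $|\tilde X|\to\tilde M^+$ is an equivariant pointed homotopy equivalence.

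The space $Y_k(\tilde M^+)$ is the one-point compactification of a regular cover of $\Conf_k(M)$ with group $\{\pm1\}\wr\mathfrak S_k$. The orientation character of $\Conf_k(M)$ is the product of the $k$ signs and the $n$-th power of the sign of the permutation. The coinvariants of $\tilde R[Y_k(\tilde X)]$ twisted by this character are $\cL_k$. So $\pi_*\cL_k$ is the Borel--Moore homology of $\Conf_k(M)$ with orientation coefficients, and we apply Poincar\'e duality. Open embeddings act by their collapse maps.
\end{proof}

For $n$ even, put $N=\Sym(U)$ and $S=\Sym(U')$, and map $S$ to $N$ by $y_\sigma\mapsto x_\sigma^2$. Then $N$ is levelwise free over $S$, so
\begin{equation}\label{eq:tensor}
\cL\simeq N\dten_SR,\qquad C(\cL)\simeq C(N)\dten_{C(S)}R.
\end{equation}
The second equivalence is the Eilenberg--Zilber theorem applied to the bar construction.

The next lemma is a multiplicative form of \cite[Theorem A]{BCT}.

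\begin{lemma}\label{lem:free}
If $n$ is odd or $p=2$, then $\cH(M)$ is a bicommutative Hopf algebra. If $M$ is also open, then $t_z$ is multiplication by the image of $z$, up to sign.
\begin{enumerate}
\item Let $n$ and $p$ be odd. Then $\cH(M)$ is free graded-commutative. It has a generator of bidegree $(w,(n+1)w-d)$ for each basis element of $H_j$ and each element of $G_{j+1}$ of weight $w$ and degree $d$.
\item Let $p=2$. Then $\cH(M)$ is the tensor product of $\cH(\R^n)$, a polynomial algebra on classes of slope at least $1$, and, if $M$ is closed, an exterior algebra on one class of bidegree $(1,n)$. The algebra $\cH(\R^n)$ is polynomial on $e$, a class $\omega$ of bidegree $(2,1)$, and classes of slope at least $3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\cL=\Lambda(U)$. For a vector space $V$ in degree zero, $\pi_*\Sym(\Sigma V)=\Lambda(V)$ naturally. Applying this levelwise gives the d\'ecalage isomorphism $\pi_d\Lambda^k(U)\cong\pi_{d+k}\Sym^k(\Sigma U)$. The functor $\Sym$ takes sums to tensor products. So $\cH(M)$ is a Hopf algebra whose product is dual to the diagonal of $U$, and it has one tensor factor for each basis element of $H$. The collapse map of $M\sqcup\R^n\to M$ induces the diagonal of $H$ followed by a projection, which identifies $t_z$.

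Part (1) now follows from Theorem \ref{thm:cartan}. For $p=2$ and $j\geq1$, the same discussion for $\R^j$ shows that the factor belonging to an element of $H_j$ is the Pontryagin algebra $\cH(\R^j)$, with slopes raised by $n-j$. For $j=0$, it is exterior on one class. By Cohen \cite[Part III]{CLM}, $\cH(\R^j)$ is polynomial on the classes $Q_{i_1}\cdots Q_{i_\ell}e$ with $1\leq i_1\leq\cdots\leq i_\ell<j$. Such a class has slope $\sum_si_s2^{s-1-\ell}$, which gives Part (2).
\end{proof}

\section{The Homology of Configuration Spaces in Even Dimensions}\label{sec:even}

In this section, $n$ is even, $p$ is odd, and $R=\F$. We calculate the derived tensor product \eqref{eq:tensor}. Fix homogeneous bases of $H$ and $H'$. Let $H^{[p]}$ be the span of the elements $\gamma_p(x)$, for the basis elements $x\in H$ of positive even degree.

\begin{lemma}\label{lem:T}
The algebra $T$ is finite-dimensional, and $\bar\Gamma\cong T\otimes\Gamma(H^{[p]})$. The map $A\to\bar\Gamma$ that extends $q$ and preserves divided powers has image in $T$.
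\end{lemma}

\begin{proof}
For $x$ of positive even degree, $\Gamma(x)=\F[x]/(x^p)\otimes\Gamma(\gamma_px)$. This gives the first two claims. By \eqref{eq:pd}, $\gamma_r(q(y))$ is a sum of products of divided powers of monomials $x'x''$. The element $\gamma_s(x'x'')$ equals $(x'x'')^s/s!$ for $s<p$. It vanishes for $s\geq p$ by \eqref{eq:pd}, since every element of $H$ of even degree has zero $p$-th power in $\bar\Gamma$.
\end{proof}

Let $W$ have as a basis the classes $\theta(x)$, where $x$ is a basis element of $H_j$ and $\theta\in G_j\setminus\{\iota_j\}$. Define $W'$ from $H''$ in the same way.

\begin{proposition}\label{prop:formal}
There is an isomorphism, preserving weight and total degree,
\[
\pi_*\cL\cong\Tor^{A\otimes\Gamma(W')}\big(\bar\Gamma\otimes\Gamma(W),\F\big).
\]
Here $A$ acts on $\bar\Gamma$ through $q$, and $\Gamma(W')$ acts through its augmentation.
\end{proposition}

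\begin{proof}
\emph{Step 1: replacing $U$ and $U'$ by their homotopy groups.}
Choose weak equivalences $H\to U$ and $H'\to U'$. Define a chain map $H'\to\Sym^2(H)$ by sending $y$ to the sum of shuffle products $q(y)$. The two resulting maps $H'\to\Sym^2(U)$ agree on homotopy groups, because $y_\sigma\mapsto x_\sigma^2$ factors through the diagonal $U'\to U\otimes U$. We work over a field, so they are homotopic.

A homotopy extends to an algebra map from $\Sym$ of the cylinder on $H'$. Both inclusions of $\Sym(H')$ into that algebra are weak equivalences of augmented algebras. Hence
\[
\cL\simeq\Sym(H)\dten_{\Sym(H')}\F,
\]
where $y$ acts by $q(y)$.

If $M$ is closed and orientable, the class $y_0$ of a point acts by $x_0^2$. So $\Sym(H)$ is free over the factor $\F[y_0]$ of $\Sym(H')$, and we may divide by $y_0$ first. In every case, we get $\cL\simeq\bar N\dten_{\bar S}\F$, where $\bar S=\Sym(H'')$, and $\bar N$ is $\Sym(H)/(x_0^2)$ in the closed orientable case and $\Sym(H)$ otherwise.

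Choose cycles for the bases of $W$ and $W'$. By Theorem \ref{thm:cartan}, they give quasi-isomorphisms of differential graded algebras
\begin{equation}\label{eq:cartan}
A\otimes\Gamma(W')\to C(\bar S),\qquad\bar\Gamma\otimes\Gamma(W)\to C(\bar N).
\end{equation}
The second map is strictly $A$-linear, since both maps $A\to C(\bar N)$ preserve divided powers and send $y$ to $q(y)$.

\emph{Step 2: the map $W'\to\pi_*\bar N$ is zero.}
Let $\theta(y)$ be a basis element of $W'$, where $\theta$ has weight $w\geq p$. By additivity, its image is a sum of terms $\theta(x'x'')$. If both factors have positive degree, the term vanishes by Lemma \ref{lem:products}. Otherwise it has the form $\theta(x_0x)=x_0^w\theta(x)$, which vanishes because $x_0^2=0$.

\emph{Step 3: trivializing the action of $\Gamma(W')$.}
The chosen cycles define a map of simplicial vector spaces $W'\to\bar S$. By Step 2, its composite to $\bar N$ extends over the cone on $W'$. Put
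\[
E=C(\Sym(\mathrm{Cone}\,W')).
\]
The augmentation $E\to\F$ is a quasi-isomorphism. By naturality of divided powers, the map $\Gamma(W')\to C(\bar N)$ factors as $\Gamma(W')\to E\to C(\bar N)$. Since $C(\bar N)$ is graded-commutative, multiplication and the augmentation give maps of $A\otimes E$-modules
\[
C(\bar N)\longleftarrow E\otimes C(\bar N)\longrightarrow\F\otimes C(\bar N).
\]
In the last two terms, $E$ acts on the first factor and $A$ on the second. Both maps are left inverse to the quasi-isomorphism $c\mapsto1\otimes c$, so they are quasi-isomorphisms.

Restrict these maps to $A\otimes\Gamma(W')$ and combine them with \eqref{eq:cartan}. This connects the pair $(C(\bar S),C(\bar N))$, by quasi-isomorphisms of algebras and modules, to the pair $(A\otimes\Gamma(W'),\bar\Gamma\otimes\Gamma(W))$ with the stated action. The proposition follows.
\end{proof}

We now prove Theorem \ref{thm:formula}.

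\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Lemma \ref{lem:T} and Proposition \ref{prop:formal},
\[
\pi_*\cL\cong\Tor^A(T,\F)\otimes\Gamma(H^{[p]})\otimes\Gamma(W)\otimes\Tor^{\Gamma(W')}(\F,\F).
\]
Dualize and apply Proposition \ref{prop:model}. The last factor is computed by the resolution recalled in Section \ref{sec:complex}. The last three factors give the following generators of $\mathcal Q$.
\begin{enumerate}
\item Each basis element of $H_j$ with $j>0$ even gives a generator of bidegree $(p,p(n-j))$.
\item Each basis element of $H_j$ gives a generator of bidegree $(w,nw-d)$ for each element $(w,d)$ of $G_j\setminus\{\iota_j\}$.
\item Each basis element of $H'_j$ gives a generator of bidegree $(2w,2nw-d)$ for each element $(w,d)$ of $G_{j+1}$ contributed by $G_j\setminus\{\iota_j\}$.\qedhere
\end{enumerate}
\end{proof}

\section{Constructing Stabilization Maps}\label{sec:stab}

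In this section, we construct $\cP$ and $\cK$, compare the action of $\cP$ with the maps $t_z$, and prove the mod $p$ stability theorems. Until Section \ref{sec:proofs}, $n$ is even and $p$ is odd.

\subsection{A Finite Free Complex}\label{sec:complex}
The algebra $A\otimes\Gamma(W')$ is a tensor product of algebras on one generator $a$. Each of these is exterior, polynomial on a class of degree zero, or \emph{truncated}, meaning $\F[a]/(a^p)$. The Cartan--Tate resolution \cite{Car,Tat} of $\F$ adjoins, with divided powers, a variable $s_a$ for each $a$ and a variable $t_a$ for each truncated $a$. Its differential is
\[
ds_a=a,\qquad dt_a=a^{p-1}s_a.
\]
The variables coming from a basis element of $H''_j$ have the degrees of the elements of $G_{j+1}$, with the weights doubled.

\begin{definition}
Let $Z$ be the sum of $H^{[p]}$, $W$, and the span of the $s_a$ and $t_a$. Give $T\otimes\Gamma(Z)$ the differential above, with each $a$ replaced by its image in $T$. Let $\cK$ be the dual complex, regraded by $i=nk-d$.

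Call $s_a$ \emph{exceptional} if $a$ is truncated and its weight is at most the top weight of $T$. Let $\cP$ be the free graded-commutative algebra on the duals of the basis elements $g$ of $Z$ that are not exceptional. The dual of $g$ acts on $\cK$ by the transpose of $\partial/\partial g$, the $T$-linear derivation with $\gamma_r(g)\mapsto\gamma_{r-1}(g)$ that kills the other variables. A generator is \emph{attached to a point} if it comes from $H_n$ or $H'_n$.
\end{definition}

The commutator of $d$ and $\partial/\partial g$ is a derivation compatible with divided powers. It vanishes on every variable, except that $[d,\partial/\partial s_a](t_a)=\pm a^{p-1}$. This is zero in $T$ unless $s_a$ is exceptional. So $\cK$ is a differential graded $\cP$-module.

The dual of $\Gamma(Z)$ is free of rank one over the algebra generated by all the $\partial/\partial g$. There are finitely many exceptional variables, and each is exterior. Since $T$ is finite-dimensional, $\cK$ is free of finite rank over $\cP$. By Proposition \ref{prop:formal}, $H(\cK)\cong\cH(M)$.

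\subsection{Comparison with Stabilization Maps for an Open Manifold}

\begin{proposition}\label{prop:geometric}
Let $M$ be open. There is a natural filtration of $\cH(M)$, finite in each bidegree, with the following property. Each generator of $\cP$ attached to a point acts on the associated graded as $\pm t_z$, for some $z\in\cH(\R^n)$ of the same bidegree. Also, $t_e$ acts on it by the transpose of $\partial/\partial x_n$ on $\Gamma(x_n)$, where $x_n$ is the fundamental class in $H_n$.
\end{proposition}

\begin{proof}
We use the filtration from the K\"unneth spectral sequence
\[
E^2=\Tor^{\pi_*S}(\pi_*N,\F)\Longrightarrow\pi_*\cL.
\]
It is natural for open embeddings and takes disjoint unions to tensor products. The quasi-isomorphisms in the proof of Proposition \ref{prop:formal} show that it collapses, and that the isomorphism of that proposition splits the filtration. For $\R^n$, we have $q=0$, and so
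\[
E^2=\pi_*N(\R^n)\otimes\Tor^{\pi_*S(\R^n)}(\F,\F).
\]

Consider the collapse map of $M\sqcup\R^n\to M$. On $H$ and $H'$, it induces the diagonal followed by projection of the second summand to degree $n$. So on $\pi_*N$ and $\pi_*S$, it induces the coproduct followed by the corresponding projection.

Given a variable $g$ from $H_n$ or $H'_n$, choose $z$ whose leading term is dual to $g$ in the monomial basis. If $g$ comes from $H_n$, the transpose of $t_z$ on $E^2$ is induced by the endomorphism $(1\otimes z)\circ\Delta=\partial/\partial g$ of $\pi_*N$. The same applies to $g=x_n$ and $z=e$.

If $g$ comes from $H'_n$, then $t_z$ is the cup product with the corresponding class in $\Ext_{\pi_*S}(\F,\F)$. Over a Hopf algebra, this agrees up to sign with the Yoneda action. That action is computed by any chain map of the Cartan--Tate resolution lifting the class. The derivation $\partial/\partial g$ is such a lift, unless $g=s_a$ with $a$ truncated. In that case, a lift is $\partial/\partial s_a-a^{p-2}s_a\,\partial/\partial t_a$. Its second term acts as zero because $s_a$ is not exceptional.
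\end{proof}

\subsection{Stable Ranges}\label{sec:proofs}
We now prove Theorems \ref{thm:all} and \ref{thm:odd}.

\begin{proof}[Proof of Theorem \ref{thm:all}]
For $n$ even and $p$ odd, we constructed $\cP$ and $\cK$ above, and Part (3) is Proposition \ref{prop:geometric}. In the other cases, take $\cK=\cH(M)$ with zero differential. Take $\cP=\cH(M)$, omitting the exterior generator if $p=2$. Then Lemma \ref{lem:free} applies, and Part (3) holds with no filtration.

Let $k_0$ be the largest weight of a basis element of $\cK$. The basis elements have nonnegative degree. The quotient in Part (1) is spanned by their multiples by monomials of slope at least $\lambda$, so it is zero for $i<\lambda(k-k_0)$. The quotient by all the generators is spanned by the basis itself.

The matrix of the differential involves only finitely many generators of $\cP$. Write $\cP=\cP_0\otimes\cP_1$, where $\cP_0$ is generated by these. Then $\cK=\cK_0\otimes\cP_1$ for a complex $\cK_0$ that is free of finite rank over the Noetherian ring $\cP_0$. So $\cH(M)\cong H(\cK_0)\otimes\cP_1$. The $\cP_0$-module $H(\cK_0)$ is finitely presented and has a rational Poincar\'e series. This gives Part (2).
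\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
We list the generators of slope less than $2-2/p$, counting also the duals of the generators of $T$ and of the exceptional variables.

For those coming from $H$, apply Lemma \ref{lem:slopes} with $\nu=n$ if $n$ is even and $\nu=n+1$ if $n$ is odd. We find $e$ and its powers, $b$ exterior classes of bidegree $(1,1)$, the exterior classes $u_r$, and the polynomial classes $v_r$. The $u_r$ and $v_r$ are attached to a point.

For $n$ even, there are also generators coming from $H''_j$. Lemma \ref{lem:slopes}(1), applied to $G_{j+1}$ with $\nu=2n$, shows that those of weight greater than $2$ have slope at least $(n-2/p)/2\geq2-1/p$. Those of weight $2$ have degree $2n-j-1$. So the only addition to the list is an exterior class of bidegree $(2,3)$, when $M$ is an orientable $4$-manifold.

Suppose that $n$ is even and $\epsilon=1$. Then $H_0=0$, so $x_n$ does not occur in $q$, and $\Gamma(x_n)$ is a tensor factor of the dual of $\cK$. Its dual is $\F[e]$. Thus in all cases there is an isomorphism of complexes
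\[
\cK\cong\F[e^\epsilon,v_1,v_2,\ldots]\otimes\Lambda(u_1,u_2,\ldots)\otimes\cK'.
\]
It follows that $e^\epsilon,v_1,v_2,\ldots$ is a regular sequence on $\cH(M)$, and that dividing by an initial segment of it commutes with homology.

We maximize $\lambda_mk-i$ over the monomials of $\cK/(e^\epsilon,v_1,\ldots,v_{m-1})$. The factor $e^{\epsilon-1}$ contributes $(\epsilon-1)\lambda_m$. Each class of bidegree $(1,1)$ contributes $\lambda_m-1$. The class $u_r$ contributes $1-2p^{r-m-1}$, which is positive exactly when $r\leq m$. The class of bidegree $(2,3)$ contributes at most $\kappa_m$. All other factors have slope at least $\lambda_m$. The total is $c_m$, which proves the vanishing.

The powers of $v_m$ are nonzero in the quotient and have slope $\lambda_m$, so the slope is optimal. For the constant, let $\xi$ be the product of $x_n^{\epsilon-1}$ and the $b$ basis elements of $H_{n-1}$. It is a cycle in the dual of $\cK'$, and we claim that it is not a boundary. For $n$ odd, the differential is zero. For $n$ even, the boundaries in $T$ lie in the ideal generated by $H_{\leq n/2}$, by the proof of Lemma \ref{lem:T}. This ideal does not contain $\xi$, since $n/2<n-1$. Multiplying a class dual to $\xi$ by $u_1\cdots u_mv_m^s$ gives, for every $s\geq0$, a nonzero class with $i=\lambda_mk-c_m+\kappa_m$.

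Finally, let $M$ be open. By Lemma \ref{lem:free} or Proposition \ref{prop:geometric}, the operators agree up to sign with maps $t_z$ on an associated graded. For finite filtrations, a map that is injective on the associated graded is injective, and its cokernel has the expected associated graded. By induction on $m$, these maps $t_z$ form a regular sequence whose quotients have the same dimensions.
\end{proof}

\begin{remark}
For a closed orientable surface of genus $g$, we have $\mathcal Q=\F[e^p]$ and
\[
T=\F[x_0,x_2]/(x_0^2,x_2^p)\otimes\Lambda(a_1,b_1,\ldots,a_g,b_g).
\]
The exterior generators of $A$ act by $2x_0a_i$ and $2x_0b_i$. The divided power generator $y$ acts by $2(x_0x_2+\sum a_ib_i)$. For the torus, $q(y)^2\neq0=q(y)^3$. So the variable $t_y$, of bidegree $(2p,2p-2)$, is a cycle exactly when $p\geq5$. This matches the dichotomy found in \cite[Theorem B]{IR}.
\end{remark}

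\section{Integral Stability for Closed Manifolds}\label{sec:integral}

In this section, $M$ is closed, $n$ is even, and $R=\Z$. A cycle $x\in C_n(U)$ representing the fundamental class gives maps of differential graded algebras $D=\Gamma_\Z(x)\to C(N)\to C(\cL)$. The element $\gamma_j(x)$ represents the fundamental class of $\Conf_j(M)$. It acts on cohomology by the transfer that sums over all ways of forgetting $j$ points (compare \cite[Section 2.3]{RW23}).

\begin{definition}
Put $\cR=C(\cL)\dten_D\Z$. Grade its weight $k$ part cohomologically by $i=nk-d$, and put $\Rel^i_k(M)=H^i(\cR_k)$.
\end{definition}

These groups are finitely generated. By \eqref{eq:tensor}, we have $\cR\simeq N_D\dten_{C(S)}\Z$, where $N_D=C(N)\dten_D\Z$.

\begin{lemma}\label{lem:bound}
Let $Y$ be a simplicial $S$-module in nonnegative weights. In each bidegree, the mod $p$ homology of $N_D\dten_{C(S)}C(Y)$ has dimension at most that of
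\[
H_*(N_D\dten\F)\otimes\pi_*(\F\dten_SY).
\]
\end{lemma}

\begin{proof}
Filter $N_D$ by weight. The algebra $C(S)$ acts on the quotients through its augmentation, and the induced filtration of the tensor product is finite in each weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
We construct a chain map $\psi\colon\cR^{*+1}_{k+2}\to\cR^*_k$ whose homotopy fibers $\cF_{k+2}$ satisfy
\begin{equation}\label{eq:fiber}
H^i(\cF_k\dten\F_p)=0\quad\text{for }i<\mu k\text{ and all primes }p.
\end{equation}
By finite generation, $H^i(\cF_k)$ then vanishes in the same range. The theorem follows from the exact sequence
\[
H^{i+1}(\cF_{k+2})\to\Rel^{i+1}_{k+2}(M)\to\Rel^i_k(M)\to H^{i+2}(\cF_{k+2}).
\]

\emph{Case 1: $n=2$.}
Collapsing onto a disk gives a map $U'\to\Sigma^2\Z$. It makes the square-zero extension $Y=\Z\oplus\Sigma^2\Z$ an $S$-algebra, with $\Sigma^2\Z$ in weight $2$. Tensor the exact sequence $\Sigma^2\Z\to Y\to\Z$ with $N_D$ over $C(S)$, and let $\psi$ be the connecting map. It lowers the weight by $2$ and $d$ by $3$, so it lowers $i$ by $1$. Its fiber is $N_D\dten_{C(S)}C(Y)$, and we apply Lemma \ref{lem:bound}.

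For every prime, including $2$, the algebra $\pi_*\Sym(\Sigma^j\F)$ is $\Gamma(\iota_j)$ when $j\leq2$. So $H_*(N_D\dten\F)=\Gamma(H_0\oplus H_1)$, and
\[
\pi_*(\F\dten_SY)=\Gamma(\Sigma H'_0\oplus\Sigma H'_1)\otimes\Tor^{\Gamma(H'_2)}(\F,Y/p).
\]
The two $\Gamma$ factors have generators of slope at least $1$. If $H'_2=0$, the $\Tor$ factor lies in bidegrees $(0,0)$ and $(2,2)$. Otherwise it is $\Tor^{\Gamma(y)}(\F,\F[y]/(y^2))$. A class of weight $k$ in $\Tor_s$ then has $i=k-s$, so we need $s\leq k/3$.

The tensor factor of $\Gamma(y)$ generated by $\gamma_{p^r}(y)$, for $r\geq1$, contributes variables with $(k,s)=(2p^r,1)$ and $(2p^{r+1},2)$. Over the factor $\F[y]/(y^p)$, the module is free if $p=2$. For odd $p$, its minimal resolution alternates between multiplication by $y^2$ and by $y^{p-2}$. This gives $(k,s)=(2pm,2m)$ and $(2pm+4,2m+1)$ for $m\geq0$. All these pairs satisfy $s\leq k/3$, which proves \eqref{eq:fiber}.

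\emph{Case 2: $n\geq4$.}
For odd $p$, apply Lemma \ref{lem:bound} with $Y=\Z$. The two factors are $\pi_*\Sym(H)\otimes_{\Gamma(x)}\F$ and $\pi_*\Sym(\Sigma H')$. By the list in the proof of Theorem \ref{thm:odd}, all their generators have slope at least $1$. So $H^i(\cR_k\dten\F_p)=0$ for $i<k$, and \eqref{eq:fiber} holds at odd primes for any choice of $\psi$.

Now let $p=2$. The Hopf algebra $\cH(\R^n)$ retracts onto its degree zero part $\F[e]$, which is dual to $D/2$. By Lemma \ref{lem:free}, we get a splitting of Hopf algebras $\cH(M)=\F[e]\otimes J$. In particular, $\pi_*(\cL/2)$ is free over $D/2$. Replace each $\cR_k$ by a finite complex of free abelian groups, and let $\cR^\vee$ be the dual. Then $H_*(\cR^\vee/2)$ is the subalgebra $J\subset\cH(M)$, compatibly with the Bockstein $\beta$.

Since $\Conf_2(\R^n)\simeq\R P^{n-1}$, there is a class $\omega'$ of bidegree $(2,2)$ with $\beta\omega'=\omega$. Both $\omega$ and $\omega'$ lie in $J$, because in weight $2$ the multiples of $e$ in $\cH(\R^n)$ have degree zero. As $J\cong\cH(M)/(e)$, Lemma \ref{lem:free}(2) shows that $\omega$ acts injectively on $J$, with cokernel vanishing for $i<3k/4$.

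Choose a chain endomorphism of $\cR^\vee/2$ that induces multiplication by $\omega'$. Lift it to a homomorphism $f$ of the bigraded group $\cR^\vee$, and put
\[
\psi^\vee=(df-fd)/2.
\]
This is a chain map of bidegree $(2,1)$, and we let $\psi$ be its transpose. On mod $2$ homology, $\psi^\vee$ induces $\beta\omega'+\omega'\beta$. We compare it with $\omega$ by studying the operator $\Theta=\beta\omega'+\omega'\beta+\omega$ on $\cH(M)$.

Let $M^\circ$ be the complement of a point, and let $x_0\in\cL$ be the corresponding vertex. Then $\cL/(x_0)$ is a model for $M^\circ$. By Lemma \ref{lem:free}, $\cH(M)=\cH(M^\circ)\oplus\zeta\,\cH(M^\circ)$, where $\zeta$ is dual to $x_0$. On $\cH(M^\circ)$, multiplication by classes from $\R^n$ is induced by a map of spaces. So the Leibniz rule for $\beta$ holds there, and $\Theta$ vanishes on $\cH(M^\circ)$.

The transpose of multiplication by $x_0$ is the derivation $\partial/\partial\zeta$, whose kernel and image are both $\cH(M^\circ)$. It commutes with $\omega$ and $\omega'$. It also commutes with $\beta$, because it comes from an integral chain map. Hence $\Theta$ has image in $\cH(M^\circ)$.

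Finally, $J=J^\circ\oplus\zeta J^\circ$, where $J^\circ=J\cap\cH(M^\circ)\cong\cH(M^\circ)/(e)$. We have shown that $\psi^\vee$ acts as $\omega$ on both $J^\circ$ and $J/J^\circ$. So it is injective on $J$, and its cokernel vanishes for $i<3k/4$. This proves \eqref{eq:fiber} for $p=2$.
\end{proof}

\begin{remark}
We note three limitations. First, unlike Himes, we assume that $M$ has finite type. Second, our operators for closed manifolds depend on choices, as his do, and we have not compared the two constructions. Third, our results in all degrees are for $\F_p$ coefficients: we do not determine the integral homology of $\Conf_k(M)$.
\end{remark}

\end{document}
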